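\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{ddd}[prop]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Rric}{\cR^{\mathrm{Ric}>0}}
\newcommand{\Rsc}{\cR^{\mathrm{scal}>0}}
\newcommand{\Rb}{\cR^{b}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\sk}{\mathrm{sk}}
\newcommand{\hq}{/\!\!/}

\title{Ricci curvature in families: an obstruction beyond the real index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The real family index and its secondary classes obstruct fibrewise positive scalar curvature, and hence fibrewise positive Ricci curvature. We construct an obstruction which separates these two conditions. It combines the Bishop--Gromov inequality with the Sullivan conjecture.

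Let $M$ be a closed manifold of dimension $n\ge 6$ with positive Ricci curvature and sufficiently many connected summands $S^m\times S^{n-m}$, $3\le m\le n/2$. The number required depends only on $n$. We show that the inclusion of the space of metrics of positive Ricci curvature on $M$ into the space of metrics of positive scalar curvature is not injective in homology. Moreover, some bundle with fibre $M$ has a fibrewise metric of positive scalar curvature and a stably null-homotopic classifying map, but no fibrewise metric of nonnegative Ricci curvature.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsubsection{}
Let $E\to T$ be a smooth bundle of closed $n$-dimensional spin manifolds. The Dirac operators of its fibres have a real index in $KO^{-n}(T)$. Bunke and Schick \cite{BS} recover part of the information lost under complexification by means of secondary classes $\hat c_k\in H^{k-1}(T;\R/\Z)$. Their examples come from Hitchin \cite{Hi}, who also gave the main geometric application of the real index. It vanishes if the fibres have positive scalar curvature, and its relative version, the index difference, detects topology in the space $\Rsc(M)$ of such metrics.

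\subsubsection{}
One would like to know how much of the geometry these invariants capture. For a single simply connected manifold of dimension at least five, the real index is the only obstruction to positive scalar curvature \cite{GL,St}. No further obstruction to positive Ricci curvature is known in this case; see \cite{Wi}, and \cite{HH} for a recent result on characteristic numbers.

For families the corresponding question concerns the inclusion
$$\iota\colon \Rric(M)\longrightarrow \Rsc(M)\ .$$
Many nontrivial classes in its source have been found \cite{KS,CSS,BEW,FR}. The closest to our setting are those of Botvinnik, Ebert and Wraith \cite{BEW}, on connected sums of many copies of $S^m\times S^m$. All these classes are detected by index theory, so they survive under $\iota$. To our knowledge it was not known, for any simply connected manifold of dimension at least five, that $\iota$ fails to be a weak equivalence.

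\subsubsection{}\label{results}
We show that for every $n\ge 6$ there are integers $h_0$ and $K$ with the following properties. Let
$$M=M_0\,\#\,h\,(S^m\times S^{n-m})\ ,\qquad 3\le m\le n/2\ ,\quad h\ge h_0\ ,$$
where $M_0$ is an arbitrary closed connected $n$-manifold.
\begin{enumerate}
\item \emph{If $\Rric(M)\ne\emptyset$, then $\iota$ is not injective on $H_j(-;\Z)$ for some $j\le K$} (Theorem \ref{main1}). The same holds with coefficients in $\F_p$, with constants depending also on the prime $p$. The dimension of the kernel in degrees $\le K$ then tends to infinity with $h$.
\item \emph{If $\Rsc(M)\ne\emptyset$, then some bundle with fibre $M$ over a closed manifold has a fibrewise metric of positive scalar curvature, but none of nonnegative Ricci curvature} (Theorem \ref{main2}).
\end{enumerate}
By Sha and Yang \cite{SY} both statements apply to the simply connected manifolds $\#\,h\,(S^m\times S^{n-m})$. The bundle in (2) can be chosen with stably null-homotopic classifying map. So the obstruction is seen neither by the real index, nor by the classes $\hat c_k$, nor by a characteristic class in any other generalized cohomology theory.

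\subsubsection{}
The obstruction arises as follows. Consider a finite set of points in a manifold of nonnegative Ricci curvature. Join two of them if their distance is less than twice the minimal one. The valency of the resulting graph is smaller than a number $r$ depending only on $n$. A family of metrics with marked points therefore gives a map to the finite complex $Y$ of graphs of valency less than $r$.

We label the points by the vector space $\F_p^r$. The central step, Theorem \ref{nofix}, says that the affine group of this space has no homotopy fixed point in the $p$-completion of $Y$. On the other hand, marked discs do not change the homology of the moduli spaces of Galatius and Randal-Williams in the stable range. This produces arbitrarily good approximations to a homotopy fixed point, provided the mapping class group acts on the homology of the space of metrics through an abelian quotient. For scalar curvature it does act in this way. We conclude that for Ricci curvature it does not.

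\subsubsection{}
Several ideas are borrowed. The packing estimate is the familiar one used by Gromov \cite{Gr}. Fixed points of affine groups on complexes of graphs were used by Kahn, Saks and Sturtevant \cite{KSS} in their work on evasiveness. Proposition \ref{building} is a homotopical variant of Farb's Helly-type argument with root subgroups \cite{Fa}, and it uses a contraction due to Quillen \cite{Qu}. For surfaces, the splitting off of permutations of marked points from stable moduli spaces appears in \cite{BT}. The combination of an abelian action on a space of metrics with the theory of Galatius and Randal-Williams is due to Botvinnik, Ebert and Randal-Williams \cite{BERW}.

\subsubsection{}
The constants come from a compactness argument, and we do not determine the degree $j$ in (1). The method says nothing about spheres. It does not decide whether a single simply connected manifold can have positive scalar curvature without admitting positive Ricci curvature.

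The results which we quote are stated in two appendices. The first concerns $p$-completion, and the second concerns diffeomorphism groups.

\section{Families with a lower Ricci bound}

\subsection{Fibrewise metrics}

\subsubsection{}
Let $M$ be a closed connected $n$-manifold. Spaces of Riemannian metrics on $M$ carry the $C^\infty$-topology, and $\Diff(M)$ acts on them by push-forward. We set
$$\Rb(M):=\{\,g \mid \mathrm{diam}(M,g)^2\,\mathrm{Ric}_g\ge -(n-1)\,g\,\}\ .$$
This invariant subspace contains all metrics of nonnegative Ricci curvature.

\subsubsection{}
Let $\cR$ be an invariant space of metrics, and let $E\to T$ be the $M$-bundle associated with a principal $\Diff(M)$-bundle $P$. A \emph{fibrewise metric in $\cR$} is a continuous section of $P\times_{\Diff(M)}\cR\to T$. Such metrics can be pulled back along maps to $T$.

\subsection{The packing estimate}

\subsubsection{}
\begin{ddd}
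A metric space has property $(P_r)$ if there are no points $x_0,\dots,x_r$ and no $\delta>0$ such that $d(x_i,x_j)\ge \delta$ for all $i\ne j$ and $d(x_0,x_i)<2\delta$ for all $i$.
\end{ddd}
This property passes to subsets. The next lemma is our only use of the Ricci bound.

\begin{lem}\label{packing}
If $g\in\Rb(M)$, then the distance function $d_g$ has property $(P_r)$ for $r=100^n$.
\end{lem}
\begin{proof}
Rescale so that the diameter is $1$. Suppose that $x_0,\dots,x_r$ and $\delta$ exist. Then $\delta\le 1$. The open balls $B(x_i,\delta/2)$ are disjoint, and for every $j$ they all lie in $B(x_j,9\delta/2)$. Choose $j$ such that $B(x_j,\delta/2)$ has the smallest volume. The Bishop--Gromov inequality gives
$$r+1\le\frac{\mathrm{vol}\,B(x_j,9\delta/2)}{\mathrm{vol}\,B(x_j,\delta/2)}\le \frac{9\int_0^{\delta/2}\sinh^{n-1}(9u)\,du}{\int_0^{\delta/2}\sinh^{n-1}(u)\,du}\ .$$
For $0\le u\le 1/2$ convexity gives $\sinh(9u)\le 2u\sinh(9/2)\le 100\sinh(u)$. Hence $r+1\le 100^n$, a contradiction.
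\end{proof}

\section{The combinatorial invariant}

\subsection{Construction of an equivariant map $\kappa$}

\subsubsection{}
In this section we fix a prime $p$ and an integer $r\ge 3$. We set
$$V:=\F_p^r\ ,\qquad L:=GL(V)\ ,\qquad G:=V\rtimes L\ .$$
The group $G$ acts on the set $V$ by affine maps.

\subsubsection{}
An \emph{edge} is a two-element subset of $V$, and a \emph{graph} is a set of edges. A graph is \emph{admissible} if it is not empty and every point of $V$ lies in fewer than $r$ of its edges.

\begin{ddd}
The finite $G$-simplicial set $Y$ is the nerve of the set of admissible graphs, ordered by inclusion.
\end{ddd}

The admissible graphs are the simplices of a simplicial complex, and $Y$ is its barycentric subdivision. We can thus identify $|Y|$ equivariantly with the space of probability measures on the set of edges whose support is admissible. Any two edges form an admissible graph, so $Y$ is connected.

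\subsubsection{}
Let $\mathcal{D}\subset\R^{V\times V}$ be the $G$-space of distance functions on the set $V$ which have property $(P_r)$.

\begin{lem}\label{kappa}
There is a continuous $G$-map $\kappa\colon \mathcal{D}\to|Y|$.
\end{lem}
\begin{proof}
For $d\in\mathcal{D}$ let $\delta>0$ be the smallest distance between distinct points. Give the edge $\{v,w\}$ the weight $\max\{0,2\delta-d(v,w)\}$. The weights depend continuously and equivariantly on $d$, and they do not all vanish. By $(P_r)$ no point lies in $r$ edges of positive weight. We obtain $\kappa(d)$ by dividing the weights by their sum.
\end{proof}

\subsection{Homotopy fixed points}

\subsubsection{}
We write $\hat X=\lim_s X_s$ for the Bousfield--Kan $\F_p$-completion of a simplicial set $X$. For a finite group $H$ let $EH$ be the bar construction. It is a contractible free $H$-simplicial set with finitely many simplices in each degree. A \emph{homotopy fixed point} in $\hat X$ is an $H$-map $EH\to\hat X$. The labels (C1)--(C5) refer to Appendix \ref{appA}.

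\subsubsection{}
Let $\Delta$ be the Tits building of $V$, i.e.~the nerve of the ordered set of subspaces $0\ne U\ne V$. It has dimension $r-2$.

\begin{prop}\label{building}
There is no $L$-map $EL\to\hat\Delta$.
\end{prop}
\begin{proof}
We index the standard basis $(e_i)$ of $V$ by $i\in\Z/r$ and define $u_i\in L$ by $u_i(v):=v+v_ie_{i+1}$. For a nonempty proper subset $I\subset \Z/r$ let $Q_I$ be generated by the $u_i$ with $i\in I$. If $j\notin I$, then $Q_I$ is unitriangular in the ordered basis $e_{j+1},e_{j+2},\dots,e_j$. Hence it is a $p$-group. Its space of fixed vectors is
$$V_I:=\{v\in V\mid v_i=0 \text{ for all } i\in I\}\ .$$

Let $\Sigma$ be the nerve of the set of these subsets $I$, ordered by reverse inclusion. It is a sphere of dimension $r-2$, and $I\mapsto V_I$ defines an embedding $a\colon \Sigma\to\Delta$. Since $\dim\Delta=r-2$, the map $a$ is nonzero on $H_{r-2}(-;\F_p)$. By (C2) the composition $\hat a\colon\Sigma\to\Delta\to\hat\Delta$ is not null-homotopic.

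Now suppose that $f\colon EL\to\hat\Delta$ is an $L$-map. Put $F:=\Map(EL,\hat\Delta)$, and let $F_I\subset F$ be the simplicial subset of $Q_I$-equivariant maps. The vertex $f$ lies in every $F_I$.

We claim that $F_I$ is contractible. Every nonzero $Q_I$-invariant subspace $U$ contains a nonzero fixed vector, because $Q_I$ is a $p$-group. The inclusions
$$U\ \supset\ U\cap V_I\ \subset\ V_I$$
therefore define a contraction of $\Delta^{Q_I}$. The claim follows from (C2) and (C5).

For a simplex $\sigma$ of $\Sigma$ let $I(\sigma)$ be the smallest subset occurring in it. If $\tau$ is a face of $\sigma$, then $I(\tau)\supset I(\sigma)$, and so $F_{I(\tau)}\subset F_{I(\sigma)}$. We compare two maps $\Sigma\to F$. The first is constant with value $f$. The second is $\hat a$ followed by the inclusion $\hat\Delta\to F$ of the constant maps. Both send each $\sigma$ into $F_{I(\sigma)}$. For the second map this holds because $Q_I$ fixes $V_J$ whenever $I\subset J$. As all $F_I$ are contractible, induction over the skeleta of $\Sigma$ gives a homotopy between the two maps which sends $|\sigma|\times[0,1]$ into $|F_{I(\sigma)}|$. Evaluation at a vertex of $EL$ turns it into a null-homotopy of $\hat a$. This is a contradiction.
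\end{proof}

\subsubsection{}
\begin{theorem}\label{nofix}
There is no $G$-map $EG\to\hat Y$.
\end{theorem}
\begin{proof}
The fixed set $Y^V$ is the nerve of the ordered set of translation invariant admissible graphs. In such a graph the point $0$ has at least one and at most $r-1$ neighbours. They span a nonzero proper subspace of $V$. This assignment preserves inclusions and commutes with $L$, so it defines an $L$-map $Y^V\to\Delta$.

The group $L=G/V$ acts on the Kan complex $\Map_V(EG,\hat Y)$. By (C5) the natural $L$-map
$$\widehat{Y^V}\longrightarrow\Map_V(EG,\hat Y)$$
is a weak equivalence. A $G$-map $EG\to\hat Y$ would be an $L$-fixed vertex of the target, and so would give a constant $L$-map from $EL$ to the target. By (C1) we would get $L$-maps $EL\to\widehat{Y^V}\to\hat\Delta$, in contradiction to Proposition \ref{building}.
\end{proof}

\subsubsection{}
This obstruction is of a secondary nature. A Sylow $p$-subgroup of $L$ fixes some vector $v\ne0$. The corresponding Sylow subgroup of $G$ fixes the admissible graph $\{\{x,x+v\}\mid x\in V\}$. So $H^*(BG;\F_p)$ injects into the equivariant cohomology of $Y$, and no class in it obstructs a homotopy fixed point.

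\subsection{Reduction to finitely many degrees}

\subsubsection{}
\begin{lem}\label{finite}
There are $k\ge1$ and $s\ge0$ such that there is no $G$-map $\sk_kEG\to Y_s$.
\end{lem}
\begin{proof}
By (C3) the sets of $G$-maps $\sk_kEG\to Y_s$ are finite. They form an inverse system indexed by $(k,s)$, whose limit is the set of $G$-maps $EG\to\hat Y$. This limit is empty by Theorem \ref{nofix}. Hence one of the finite sets is empty.
\end{proof}

We fix such $k$ and $s$ and set $K=K(p,r):=k+2$.

\subsubsection{}
We can now state the obstruction in the form in which it will be used.

\begin{theorem}\label{obstruction}
Let $A$ be a nonempty $G$-space and $\phi\colon A\to B$ a $G$-invariant map which induces isomorphisms on $H_i(-;\F_p)$ for $i\le K$. Then there are a finite free $G$-CW-complex $A'$ and a $G$-map $A'\to A$ such that $A'$ admits no $G$-map to $\mathcal{D}$. In particular, there is no $G$-map $A\to\mathcal{D}$.
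\end{theorem}
\begin{proof}
The map $\phi$ is invariant and bijective on path components. After restricting to one component we may assume that $A$ and $B$ are path connected. Consider the free $G$-simplicial set $S:=EG\times\Sing A$. Suppose that $|S'|$ has a $G$-map to $\mathcal{D}$ for every finite invariant simplicial subset $S'\subset S$. It suffices to derive a contradiction.

Composing with $\kappa$ and $|Y|\to|Y_s|$ and using (C1), we get a simplicial $G$-map $S'\to Y_s$. For each $S'$ the set of such maps is therefore nonempty, and it is finite by (C3). So the inverse limit of these sets is nonempty. In other words, there is a $G$-map $S\to Y_s$.

The map $\hat S\to\widehat{\Sing B}$ induced by $\phi$ is $G$-invariant. Let $\Phi$ be its homotopy fibre over a vertex, formed with the path space. This is a Kan complex with a $G$-action and a $G$-map to $\hat S$. It is $(k-1)$-connected by (C4). Since $G$ acts freely on $EG$, we can construct a $G$-map $\sk_kEG\to\Phi$ one orbit of simplices at a time. We obtain $G$-maps
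$$\sk_kEG\longrightarrow\Phi\longrightarrow\hat S\longrightarrow\widehat{Y_s}\longleftarrow Y_s\ .$$
The last map is a weak equivalence by (C3). Now (C1) gives a $G$-map $\sk_kEG\to Y_s$, contrary to the choice of $k$ and $s$.
\end{proof}

\section{The universal family}

\subsection{Marked discs}

\subsubsection{}\label{setup}
We fix $n\ge6$ and a prime $p$, and set
$$r:=100^n\ ,\qquad K:=K(p,r)\ ,\qquad q:=3K+8\ ,\qquad h_0:=2q\ .$$
For the rest of this section
$$M=M_0\,\#\,h\,(S^m\times S^{n-m})\ ,\qquad 3\le m\le n/2\ ,\quad h\ge h_0\ ,$$
where $M_0$ is any closed connected $n$-manifold. The constants announced in \ref{results} are those for $p=2$.

\subsubsection{}\label{action}
Let $W=W_{q,1}$ be the complement of an open disc in $\#\,q\,(S^m\times S^m)$. Let $\Gamma:=\Diff_\partial(W)$ be its group of diffeomorphisms which are the identity near the boundary. We define an action of $\Gamma$ on $M$ together with an equivariant embedding $W\subset M$.

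If $n=2m$, we embed $W$ in $M$ and extend diffeomorphisms by the identity. If $n=2m+l$ with $l\ge1$, then $W\times D^{l+1}$ is the boundary connected sum of $2q$ copies of $S^m\times D^{m+l+1}$. Hence
$$(W\times S^l)\cup(\partial W\times D^{l+1})\ \cong\ \#\,2q\,(S^m\times S^{n-m})\ .$$
The group $\Gamma$ acts on the first piece through the factor $W$, and trivially on the second. We attach the remaining summands of $M$ along a disc in the second piece, and we embed $W$ as $W\times\{*\}$.

In both cases the action is supported in a submanifold $X\subset M$ which is the complement of an open disc in a connected sum of at most $h_0$ copies of $S^m\times S^{n-m}$.

\subsubsection{}
Let $\Pi$ be the commutator subgroup of $\pi_0\Gamma$. It is perfect by Theorem \ref{perfect}.

\begin{lem}\label{scal}
The group $\Pi$ acts trivially on $H_*(\Rsc(M);\Lambda)$ for every abelian group $\Lambda$.
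\end{lem}
\begin{proof}
The manifold $M$ is obtained from $M\setminus\mathrm{int}\,X$ by attaching cells of dimensions $m$, $n-m$ and $n$, all of which are at least $3$. The homotopy fibre of the tangential $2$-type $\xi$ of $M$ has no homotopy groups in degrees $\ge2$. Two $\xi$-structures on $M$ which agree outside $\mathrm{int}\,X$ are therefore homotopic. So every element of $\Gamma$ preserves the $\xi$-structure of $M$ up to homotopy, and Theorem \ref{frenck} applies.
\end{proof}

\subsubsection{}
Let $\theta\colon C\to BO(2m)$ be the $m$-connected cover, and orient the pull-back $\theta^*\gamma$ of the universal bundle. A $\theta$-structure on a $2m$-manifold is a bundle map from its tangent bundle to $\theta^*\gamma$. It induces an orientation.

The manifold $W$ is parallelizable, so we can choose a $\theta$-structure on it. Let $\cS$ be the space of all $\theta$-structures on $W$ which agree with this one over $\partial W$. The pair $(W,\partial W)$ is $(m-1)$-connected, and the fibre of $\theta$ has no homotopy groups in degrees $\ge m$. By obstruction theory $\cS$ is weakly contractible.

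We also fix a $\theta$-structure $\ell_D$ on $D:=D^{2m}$. Let $\Emb$ be the connected space of orientation preserving embeddings $V\times D\to\mathrm{int}\,W$, and put
$$\tilde\cS:=\{(e,\ell)\in\Emb\times\cS\mid e^*\ell=\ell_D\text{ on every disc }\{v\}\times D\}\ .$$
The group $\Gamma$ acts on $\cS$ and $\tilde\cS$. The group $G$ acts on $\tilde\cS$ by relabelling the discs, and the two actions commute. Forgetting $e$ gives a $G$-invariant map of Borel constructions
$$\phi\colon A:=\tilde\cS\hq\Gamma\longrightarrow B:=\cS\hq\Gamma\simeq B\Gamma\ .$$

\subsubsection{}
A local coefficient system is called \emph{abelian} if its monodromy group is abelian.

\begin{lem}\label{stable}
The spaces $A$ and $B$ are path connected. For every abelian coefficient system on $B$ the map $\phi$ induces isomorphisms in homology in degrees $\le K+1$.
\end{lem}
\begin{proof}
Let $\mathcal{F}$ be the space of $\theta$-structures on $D$ which induce the same orientation as $\ell_D$. It is equivalent to the oriented frame bundle of $\theta^*\gamma$. Since $C$ is simply connected, $\mathcal{F}$ is connected and its fundamental group is generated by a loop of rotations of $D$. The space $\tilde\cS$ is a fibre of the Serre fibration
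$$\Emb\times\cS\longrightarrow\prod_{v\in V}\mathcal{F}\ ,\qquad (e,\ell)\longmapsto e^*\ell\ .$$
The total space is connected. The map is onto on fundamental groups, since the discs can be rotated one at a time. Hence $\tilde\cS$ and $A$ are nonempty and connected.

By the disc theorem and the isotopy extension theorem, $\Gamma$ acts transitively on $\Emb$ and the orbit map has local sections. Fix $e_0\in\Emb$ and let $W^\circ$ be the complement of the interior of its image. The stabilizer of $e_0$ contains $\Diff_\partial(W^\circ)$ as a weakly equivalent subgroup. The fibre $\cS^\circ$ of $\tilde\cS$ over $e_0$ is the space of $\theta$-structures on $W^\circ$ with prescribed boundary values. Thus
$$A\simeq\cS^\circ\hq\Diff_\partial(W^\circ)\ ,$$
and $\phi$ is the map which glues on the $\theta$-cobordism $([0,1]\times\partial W)\sqcup(V\times D)$.

This cobordism is $(2m-1)$-connected relative to $\partial W^\circ$. Any map $W^\circ\to C$ is $m$-connected, because $W^\circ$ is $(m-1)$-connected and $C$ is $m$-connected. Finally, $W^\circ$ contains a copy of $W_{q,1}$, which is equivalent to a wedge of $m$-spheres, and so any map from it to $C$ is null-homotopic. Theorem \ref{grw} gives an isomorphism in degrees $i$ with $3i\le q-5=3K+3$.
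\end{proof}

\subsubsection{}
\begin{prop}\label{pullback}
Let $Z\to B$ be a Serre fibration with nonempty fibre $Z_0$. Assume that the coefficient systems $H_j(Z_0;\F_p)$ on $B$ are abelian for $j\le K$. Then the $G$-invariant map $A\times_BZ\to Z$ induces isomorphisms on $H_i(-;\F_p)$ for $i\le K$.
\end{prop}
\begin{proof}
We write relative homology for the homology of a map, and use the spectral sequence
$$E^2_{i,j}=H_i\big(B,A;H_j(Z_0;\F_p)\big)\ \Longrightarrow\ H_{i+j}(Z,A\times_BZ;\F_p)\ .$$
By Lemma \ref{stable} we have $E^2_{i,j}=0$ for $i\le K+1$ and $j\le K$. We also have $E^2_{0,j}=0$ for all $j$, since $A$ is nonempty and $B$ is connected. So the abutment vanishes in degrees $\le K+1$.
\end{proof}

\subsection{The homology of the space of metrics}

\subsubsection{}
\begin{theorem}\label{nonabelian}
Let $M$ be as in \ref{setup}, and let $\cR\subset\Rb(M)$ be a nonempty $\Gamma$-invariant subspace. Let $\Lambda$ be $\F_p$ or $\Z$. Then $\Pi$ acts nontrivially on $H_j(\cR;\Lambda)$ for some $j\le K$.
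\end{theorem}
\begin{proof}
Suppose that $\Pi$ acts trivially on $H_j(\cR;\F_p)$ for all $j\le K$. Then Proposition \ref{pullback} applies to $Z:=(\cR\times\cS)\hq\Gamma$, and $A\times_BZ=(\cR\times\tilde\cS)\hq\Gamma$. To a point $(g,e,\ell)$ of $\cR\times\tilde\cS$ we assign the distance function
\begin{equation}\label{dist}
(v,w)\longmapsto d_g\big(e(v,0),e(w,0)\big)
\end{equation}
on $V$, using $W\subset M$. It lies in $\mathcal{D}$ by Lemma \ref{packing}. The assignment is continuous, $\Gamma$-invariant and $G$-equivariant. It therefore defines a $G$-map $A\times_BZ\to\mathcal{D}$, in contradiction to Theorem \ref{obstruction}. This proves the assertion for $\F_p$.

For $\Z$ we use the following observation.
\begin{itemize}
\item[$(*)$] If $\Pi$ acts trivially on a submodule $N$ of a module $H$ and on $H/N$, then it acts trivially on $H$.
\end{itemize}
Indeed, the action is then given by a homomorphism from the perfect group $\Pi$ to the abelian group $\mathrm{Hom}(H/N,N)$. By $(*)$ and the universal coefficient sequence, a trivial action on $H_j(\cR;\Z)$ for all $j\le K$ would imply a trivial action on $H_j(\cR;\F_p)$ for all $j\le K$.
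\end{proof}

\subsubsection{}
\begin{theorem}\label{main1}
Let $M$ be as in \ref{setup} and assume that $\Rric(M)\neq\emptyset$. Let $\Lambda$ be $\F_p$ or $\Z$. Then
$$\iota_*\colon\bigoplus_{j\le K}H_j(\Rric(M);\Lambda)\longrightarrow\bigoplus_{j\le K}H_j(\Rsc(M);\Lambda)$$
is not injective. For $\Lambda=\F_p$ its kernel has dimension at least $\sqrt{\lfloor h/h_0\rfloor}$.
\end{theorem}
\begin{proof}
Let $H$ be the source of $\iota_*$ and $N$ its kernel. The group $\Pi$ acts nontrivially on $H$ by Theorem \ref{nonabelian}, and trivially on $H/N$ by Lemma \ref{scal}. By $(*)$ it acts nontrivially on $N$. In particular $N\ne0$.

Now let $\Lambda=\F_p$ and $t:=\lfloor h/h_0\rfloor$. The construction of \ref{action} gives $t$ actions of $\Gamma$ on $M$ with disjoint supports. They commute with each other and preserve $N$. For each of them the image of $\Pi$ in $GL(N)$ is nontrivial and perfect. So the $i$-th image contains elements $a_i,b_i$ which do not commute. If $\sum_i\lambda_ia_i=0$ in $\mathrm{End}(N)$, then taking the commutator with $b_j$ shows that $\lambda_j=0$. Hence $\dim\mathrm{End}(N)\ge t$.
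\end{proof}

\subsection{Bundles without a fibrewise Ricci bound}

\subsubsection{}
We call a map to a pointed connected space $B$ \emph{stably null-homotopic} if its composition with $B\to\Omega^\infty\Sigma^\infty B$ is null-homotopic. Such a map annihilates the reduced cohomology of $B$ in every generalized cohomology theory.

\begin{theorem}\label{main2}
Let $M$ be as in \ref{setup} and assume that $\Rsc(M)\ne\emptyset$. Then there is a smooth bundle $E\to T$ over a closed manifold, with fibre $M$ and structure group $\Gamma$, which has the following properties.
\begin{enumerate}
\item It has a smooth fibrewise metric of positive scalar curvature.
\item Its classifying map $T\to B\Gamma$ is stably null-homotopic.
\item It has no fibrewise metric in $\Rb(M)$. In particular, it has no fibrewise metric of nonnegative Ricci curvature.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Z_1:=(\Rsc(M)\times\cS)\hq\Gamma$. Let $Z_2\to B$ be the pull-back of the path fibration of $\Omega^\infty\Sigma^\infty B$, and put $Z:=Z_1\times_BZ_2$. The homology of the fibre of $Z_1$ is an abelian coefficient system by Lemma \ref{scal}. The same holds for $Z_2$, because an infinite loop space has an abelian fundamental group. By the K\"unneth formula Proposition \ref{pullback} applies to $Z$.

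Theorem \ref{obstruction} now provides a finite free $G$-complex $A'$ with a $G$-map to $A\times_BZ$, but without a $G$-map to $\mathcal{D}$. The composition $A'\to Z$ is $G$-invariant, so it descends to the finite complex $T_0:=A'/G$. The map $T_0\to Z\to B\to B\Gamma$ classifies an $M$-bundle $E_0\to T_0$. Its lift to $Z_1$ is a fibrewise metric of positive scalar curvature, and its lift to $Z_2$ shows that it is stably null-homotopic.

The map $A'\to A$ assigns to every $x\in A'$ an injection of $V$ into the fibre of $E_0$ over the image of $x$, given by the centres of the discs. This assignment is continuous and $G$-equivariant. If $E_0$ had a fibrewise metric in $\Rb(M)$, then formula \eqref{dist} and Lemma \ref{packing} would give a $G$-map $A'\to\mathcal{D}$. So there is no such metric.

It remains to replace $T_0$ by a closed manifold. Choose a compact smooth manifold with boundary which is homotopy equivalent to $T_0$, and let $T$ be its double. There are maps $T_0\to T\to T_0$ whose composition is homotopic to the identity. Let $E$ be the pull-back of $E_0$ to $T$. It satisfies (2), and it satisfies (3) because it pulls back to $E_0$. By smooth approximation of the transition functions we may assume that $E$ is a smooth bundle. Positivity of the scalar curvature is an open condition, so we can smooth the fibrewise metric as well.
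\end{proof}

\subsection{Examples and the relation with the real index}

\subsubsection{}
The manifolds $\#\,h\,(S^m\times S^{n-m})$ have metrics of positive Ricci curvature \cite{SY}. So Theorems \ref{main1} and \ref{main2} apply to simply connected spin manifolds in every dimension $n\ge6$. These manifolds show that Gromov's bound on Betti numbers \cite{Gr} fails under a lower Ricci bound. Theorem \ref{main2} restores a bound for families. If $M$ has positive scalar curvature, and every $M$-bundle with fibrewise positive scalar curvature also admits fibrewise nonnegative Ricci curvature, then $M$ has fewer than $h_0$ summands $S^m\times S^{n-m}$ for each $m$ with $3\le m\le n/2$.

\subsubsection{}
No spin structure is needed. For example, $M=\mathbb{CP}^4\,\#\,h\,(S^4\times S^4)$ is simply connected and not spin, and it has positive Ricci curvature by Burdick \cite{Bu1,Bu2}. The index difference is not defined for this manifold. Theorem \ref{main1} nevertheless shows that $\Rric(M)$ is not contractible for $h\ge h_0$.

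\subsubsection{}
Finally let $M$ be spin. The index difference is defined on all of $\Rsc(M)$, so it annihilates the homology classes found in Theorem \ref{main1}.

The submanifold $X$ is simply connected and has connected boundary. Hence the action of $\Gamma$ lifts uniquely to an action on the spin structure which is trivial outside $X$. The bundle of Theorem \ref{main2} thus has a fibrewise spin structure. Its real index vanishes by (1) and the Lichnerowicz formula. By \cite[Section 3.1]{BS} all its classes $\hat c_k$ vanish too. If we twist the Dirac operator by a real bundle associated with the vertical tangent bundle, then the index is pulled back from $B\Gamma$. By (2) it equals the corresponding index of the product bundle $T\times M$.

\appendix

\section{Completion at a prime}\label{appA}

\subsubsection{}
We use the following standard lifting principle for a finite group $H$.
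\begin{itemize}
\item[(C1)] Let $S$ be a free $H$-simplicial set, and let $X\to X'$ be an $H$-map of Kan complexes which is a weak equivalence. Then every $H$-map $S\to X'$ lifts to $X$ up to equivariant homotopy.
\end{itemize}
Taking $X'=\Sing|X|$, we see that a continuous $H$-map $|S|\to|X|$ yields a simplicial $H$-map $S\to X$.

\subsubsection{}
For a simplicial set $X$ let $\F_pX$ be the simplicial set of formal $\F_p$-linear combinations of simplices with coefficient sum $1$. Iteration gives a cosimplicial object. Its partial totalizations $X_s$ form a tower of fibrations of Kan complexes with limit $\hat X$. The tower and the map $X\to\hat X$ are functorial, so group actions pass to them. We need the following facts from \cite{BK}.
\begin{itemize}
\item[(C2)] The map $X\to\hat X$ is injective on $H_*(-;\F_p)$. If $X$ is weakly contractible, then so is $\hat X$ \cite[I.5]{BK}.
\item[(C3)] If $X$ has finitely many simplices in each degree, then so has $X_s$; this is immediate from the definition. If $X$ is connected, then $X_s$ is $\F_p$-nilpotent, and hence $X_s\to\widehat{X_s}$ is a weak equivalence \cite[III.5]{BK}.
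\item[(C4)] If a map $X\to X'$ of connected simplicial sets induces isomorphisms on $H_i(-;\F_p)$ for $i\le k+2$, then the homotopy fibre of $\hat X\to\hat X'$ is $(k-1)$-connected \cite[I.6.2 and IV.5.1]{BK}. This range is not the optimal one.
\end{itemize}

\subsubsection{}
The generalized Sullivan conjecture is a theorem of Carlsson \cite{Ca}, Lannes \cite{La} and Dwyer, Miller and Neisendorfer \cite{DMN}, extending Miller's theorem \cite{Mi}.
\begin{itemize}
\item[(C5)] Let a finite $p$-group $Q$ act on a finite simplicial set $X$, and let $S$ be a contractible free $Q$-simplicial set. Then the natural map $\widehat{X^Q}\to\Map_Q(S,\hat X)$ is a weak equivalence.
\end{itemize}

\section{Diffeomorphism groups}\label{appB}

\subsubsection{}
Let $m\ge3$, and let $\theta\colon C\to BO(2m)$ be a fibration with $C$ simply connected. For a compact $2m$-manifold $U$ with a $\theta$-structure $\ell$, consider the Borel construction of $\Diff_\partial(U)$ acting on the space of $\theta$-structures which agree with $\ell$ over $\partial U$. Let $\mathcal{M}(U,\ell)$ be the path component of $\ell$ in it. The next statement is \cite[Corollary 1.7]{GRW2}, combined with the estimate of the $\theta$-genus in \cite[Section 1.1]{GRW1}.

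\begin{theorem}[Galatius, Randal-Williams]\label{grw}
Assume that the map $U\to C$ underlying $\ell$ is $m$-connected, and that it is null-homotopic on an embedded copy of $W_{q,1}$ with $q\ge8$. Let $(U',\ell')$ be obtained from $(U,\ell)$ by gluing on a $\theta$-cobordism which is $(m-1)$-connected relative to $\partial U$. Then, for every abelian coefficient system on the target, the map $\mathcal{M}(U,\ell)\to\mathcal{M}(U',\ell')$ induces an isomorphism on $H_i$ for $3i\le q-5$.
\end{theorem}

\begin{theorem}[{\cite[Section 1.2]{GRW1}}]\label{perfect}
For $m\ge3$ and $q\ge7$ the commutator subgroup of $\pi_0\Diff_\partial(W_{q,1})$ is perfect.
\end{theorem}

\subsubsection{}
Let $M$ be a closed connected $n$-manifold. Factor the map classifying $TM\oplus\R$ as a $2$-connected map $M\to C'$ followed by a fibration $\xi\colon C'\to BO(n+1)$ whose fibre has no homotopy groups in degrees $\ge2$. Then $\xi$ is the (stabilized) tangential $2$-type of $M$, and the factorization is a $\xi$-structure on $M$. The following result is proved in \cite[Section 3]{Fr}. Its simply connected spin case is Theorem A of that paper, and an earlier abelianness theorem is contained in \cite{BERW}.

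\begin{theorem}[Frenck]\label{frenck}
Let $n\ge6$. The action up to homotopy of the $\xi$-structured mapping class group of $M$ on $\Rsc(M)$ factors through the mapping torus homomorphism to the bordism group $\Omega^\xi_{n+1}$. In particular, the diffeomorphisms which preserve the $\xi$-structure up to homotopy act on the homology of $\Rsc(M)$ through an abelian group.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BT} C.-F. B\"odigheimer and U. Tillmann. Stripping and splitting decorated mapping class groups. In \emph{Cohomological methods in homotopy theory}, Progr. Math. 196, Birkh\"auser, 2001, 47--57.

\bibitem{BERW} B. Botvinnik, J. Ebert and O. Randal-Williams. Infinite loop spaces and positive scalar curvature. \emph{Invent. Math.} 209 (2017), 749--835.

\bibitem{BEW} B. Botvinnik, J. Ebert and D. J. Wraith. On the topology of the space of Ricci-positive metrics. \emph{Proc. Amer. Math. Soc.} 148 (2020). arXiv:1809.11050.

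\bibitem{BK} A. K. Bousfield and D. M. Kan. \emph{Homotopy limits, completions and localizations}. Lecture Notes in Math. 304, Springer, 1972.

\bibitem{BS} U. Bunke and T. Schick. Real secondary index theory. \emph{Algebr. Geom. Topol.} 8 (2008). arXiv:math/0309417.

\bibitem{Bu1} B. L. Burdick. Ricci-positive metrics on connected sums of projective spaces. \emph{Differential Geom. Appl.} 62 (2019), 212--233.

\bibitem{Bu2} B. L. Burdick. Metrics of positive Ricci curvature on the connected sums of products with arbitrarily many spheres. \emph{Ann. Global Anal. Geom.} 58 (2020), 433--476.

\bibitem{Ca} G. Carlsson. Equivariant stable homotopy and Sullivan's conjecture. \emph{Invent. Math.} 103 (1991), 497--525.

\bibitem{CSS} D. Crowley, T. Schick and W. Steimle. Harmonic spinors and metrics of positive curvature via the Gromoll filtration and Toda brackets. \emph{J. Topol.} 11 (2018). arXiv:1612.04660.

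\bibitem{DMN} W. Dwyer, H. Miller and J. Neisendorfer. Fibrewise completion and unstable Adams spectral sequences. \emph{Israel J. Math.} 66 (1989), 160--178.

\bibitem{Fa} B. Farb. Group actions and Helly's theorem. \emph{Adv. Math.} 222 (2009), 1574--1588.

\bibitem{Fr} G. Frenck. The action of the mapping class group on metrics of positive scalar curvature. \emph{Math. Ann.} 382 (2022). arXiv:1912.08613.

\bibitem{FR} G. Frenck and J. Reinhold. Bundles with non-multiplicative $\hat A$-genus and spaces of metrics with lower curvature bounds. arXiv:2010.04588.

\bibitem{GRW1} S. Galatius and O. Randal-Williams. Homological stability for moduli spaces of high dimensional manifolds. I. \emph{J. Amer. Math. Soc.} 31 (2018), 215--264. arXiv:1403.2334.

\bibitem{GRW2} S. Galatius and O. Randal-Williams. Homological stability for moduli spaces of high dimensional manifolds. II. \emph{Ann. of Math.} 186 (2017), 127--204. arXiv:1601.00232.

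\bibitem{Gr} M. Gromov. Curvature, diameter and Betti numbers. \emph{Comment. Math. Helv.} 56 (1981), 179--195.

\bibitem{GL} M. Gromov and H. B. Lawson. The classification of simply connected manifolds of positive scalar curvature. \emph{Ann. of Math.} 111 (1980), 423--434.

\bibitem{Hi} N. Hitchin. Harmonic spinors. \emph{Adv. Math.} 14 (1974), 1--55.

\bibitem{HH} G. H\"ohn and P. H\"ohn. The kernel of the $\hat A$-genus in rational spin bordism is generated by Ricci-positive manifolds. arXiv:2606.19505.

\bibitem{KSS} J. Kahn, M. Saks and D. Sturtevant. A topological approach to evasiveness. \emph{Combinatorica} 4 (1984), 297--306.

\bibitem{KS} M. Kreck and S. Stolz. Nonconnected moduli spaces of positive sectional curvature metrics. \emph{J. Amer. Math. Soc.} 6 (1993), 825--850.

\bibitem{La} J. Lannes. Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire. \emph{Publ. Math. IH\'ES} 75 (1992), 135--244.

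\bibitem{Mi} H. Miller. The Sullivan conjecture on maps from classifying spaces. \emph{Ann. of Math.} 120 (1984), 39--87.

\bibitem{Qu} D. Quillen. Homotopy properties of the poset of nontrivial $p$-subgroups of a group. \emph{Adv. Math.} 28 (1978), 101--128.

\bibitem{SY} J.-P. Sha and D.-G. Yang. Positive Ricci curvature on the connected sums of $S^n\times S^m$. \emph{J. Differential Geom.} 33 (1991), 127--137.

\bibitem{St} S. Stolz. Simply connected manifolds of positive scalar curvature. \emph{Ann. of Math.} 136 (1992), 511--540.

\bibitem{Wi} B. Wilking. Nonnegatively and positively curved manifolds. \emph{Surv. Differ. Geom.} 11 (2007). arXiv:0707.3091.

\end{thebibliography}

\end{document}
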